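\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\PSL{\operatorname{PSL}}
\def\PGL{\operatorname{PGL}}
\def\ad{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Zh{\widehat{\mathbb{Z}}}
\def\Af{\mathbb{A}_{\mathrm{f}}}

\begin{document}

\title{Equidistribution of approximate Hecke eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a system of numbers $\lambda_p\in[-2,2]$, and consider a sequence of unit vectors $F$ on congruence quotients of $\PSL_2(\R)$ that satisfy $T_pF=\lambda_pF$ asymptotically for each fixed prime $p$. We show that for almost every system, every limit of the masses of every such sequence, pushed forward to level one, is a multiple of Haar measure. Nothing is assumed at the real place, and the levels need not grow.

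In particular, up to escape of mass, equidistribution in the weight and level aspects holds for all vectors in subspaces of positive relative dimension cut out by finitely many Hecke operators. The proof shows that, for sufficiently regular systems, a failure of equidistribution forces the Rankin--Selberg series of the system to vanish at $1/2$. Automorphic systems have this zero and random ones do not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of result}
The quantum unique ergodicity problem of Rudnick and Sarnak \cite{RS} asks how the mass of an automorphic form spreads out as the form varies. Put
\[
G=\PGL_2^+(\R)=\PSL_2(\R),\qquad X_0(q)=\Gamma_0(q)\backslash G,\qquad X=X_0(1),
\]
and let $\mu$ be the invariant probability measure on $X$. For $F\in L^2(X_0(q))$, let $\mu_F$ be the pushforward to $X$ of $|F|^2\,dg$. We view a cusp form $f\in S_k(\Gamma_0(q))$ of even weight as the function $g\mapsto (f|_kg)(i)$. The following theorem is due to Holowinsky and Soundararajan \cite{HS} in level one, to Nelson \cite{Ne} in squarefree level, and to Nelson, Pitale and Saha \cite{NPS} in general. Its level aspect was conjectured by Kowalski, Michel and VanderKam \cite{KMV}.

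\begin{theorem}[Mass equidistribution for newforms]\label{thm:known}
If $f$ runs through $L^2$-normalized holomorphic newforms of weight $k$ and level $q$ with $kq\to\infty$, then $\mu_f\to\mu$.
\end{theorem}

The proofs use the exact Hecke relations at all primes up to a power of $kq$, together with the Riemann hypothesis over finite fields. It is natural to ask how much of this structure is responsible for the conclusion. We show that, for typical eigenvalues, approximate Hecke relations at boundedly many primes already suffice, even without holomorphy.

Normalize the Hecke operators $T_p$ $(p\nmid q)$ so that their tempered spectrum is $[-2,2]$. A \emph{system} is a sequence $\lambda=(\lambda_p)\in\prod_p[-2,2]$.

\begin{definition}
A \emph{$\lambda$-quasimode} is a sequence of unit vectors $F_j\in L^2(X_0(q_j))$ such that, for each prime $p$, we have $p\nmid q_j$ for all large $j$ and
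\[
\|T_pF_j-\lambda_pF_j\|\longrightarrow0 .
\]
A \emph{limit} of the quasimode is a weak-$*$ limit of a subsequence of the $\mu_{F_j}$, the test functions being $C_c(X)$.
\end{definition}

No uniformity in $p$ is required. Let $\mathbb P$ be the product over $p$ of the Plancherel measures
\[
\frac{p+1}{\pi}\,\frac{\sqrt{1-x^2/4}}{(p^{1/2}+p^{-1/2})^2-x^2}\,dx\qquad(-2\le x\le2).
\]
By Serre \cite{Se}, this is the limiting distribution of the Hecke eigenvalues on $S_k(\Gamma_0(q))$.

\begin{theorem}[Mass equidistribution for Hecke quasimodes]\label{thm:main}
For $\mathbb P$-almost every system $\lambda$, every limit of every $\lambda$-quasimode equals $c\mu$ for some $c\in[0,1]$.
\end{theorem}

Here is a finitary form. A \emph{box} is a product $I=\prod_{p\le P}I_p$ of nondegenerate subintervals of $[-2,2]$. If $q$ has no prime factor $\le P$, let $L^2(q;I)$ be the corresponding joint spectral subspace of $L^2(X_0(q))$ for the operators $T_p$ with $p\le P$. It contains all linear combinations of holomorphic and Maass eigenforms of level $q$ whose eigenvalues lie in $I$, whatever their weights and Laplace eigenvalues. Let $S_k(q;I)$ be its intersection with $S_k(\Gamma_0(q))$.

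\begin{corollary}\label{cor:boxes}
Let $\eps>0$, and let $\phi\in C_c(X)$ satisfy $\mu(\phi)=0$. There exist $P$ and finitely many disjoint boxes $I$, of total $\mathbb P$-measure greater than $1-\eps$, such that
\[
|\mu_F(\phi)|\le\eps\|F\|^2\qquad\text{for all }F\in L^2(q;I),
\]
for each of these boxes and each $q$ without prime factors $\le P$. As $k+q\to\infty$ through such $q$, each $S_k(q;I)$ has relative dimension tending to $\mathbb P(I)>0$ in $S_k(\Gamma_0(q))$.
\end{corollary}

Theorem \ref{thm:main} follows from a criterion for individual systems. Define multiplicative coefficients $\lambda(n)$ by $\sum_{j\ge0}\lambda(p^j)x^j=(1-\lambda_px+x^2)^{-1}$, and set
\[
L(s)=\sum_{n\ge1}\frac{\lambda(n)^2}{n^s}=\prod_pL_p(s)\qquad(\Re s>1).
\]

\begin{definition}\label{def:regular}
A system is \emph{regular} if it has the following properties.
\begin{enumerate}
\item[(R1)] For all coprime $a,Q$ we have $\sum_{p\le x,\ p\equiv a\,(Q)}\lambda_p^2\sim x/(\varphi(Q)\log x)$.
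\item[(R2)] $\sum_p(|\lambda_p|-1)^2/p=\infty$.
\item[(R3)] $\sum_{n\le x}\lambda(n)^2=\kappa x+O(x^{1-\delta})$ for some $\kappa,\delta>0$.
\item[(R4)] $L(s)$ continues holomorphically along the real interval $(\frac12,1)$ and has no zero there.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $\lambda$ be regular. If some $\lambda$-quasimode has a limit that is not a multiple of $\mu$, then
\begin{equation}\label{eq:bias}
L(\sigma)=O(\sigma-\tfrac12)\qquad\text{as }\sigma\downarrow\tfrac12 .
\end{equation}
\end{theorem}

\begin{remark}
Exceptional systems exist. A fixed eigenform $f$ of level one, repeated indefinitely, is a quasimode whose limit is not uniform. Its series $L(s)=\zeta(s)L(\ad f,s)/\zeta(2s)$ does satisfy \eqref{eq:bias}. For a regular system, \eqref{eq:bias} asks the numbers $\lambda_p^2$ to be slightly smaller than $1$ on average, which is a Chebyshev bias in the sense of \cite{RuS}. For a random system, $|L(\sigma)|$ has size $(\sigma-\frac12)^{1/2+o(1)}$ along a sequence $\sigma\downarrow\frac12$.
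\end{remark}

\begin{remark}
The constant $c$ cannot be removed, for any $\lambda$. By Kronecker's theorem choose $t_j$ with $2\cos(t_j\log p)\to\lambda_p$ for each $p$, and let $0\ne\psi\in C_c^\infty(1,2)$. The functions given on the standard fundamental domain by $\psi(j^{-1}\log y)\,y^{1/2+it_j}$ form, once normalized, a $\lambda$-quasimode whose mass escapes.
\end{remark}

\begin{remark}
Corollary \ref{cor:boxes} bounds an operator norm, whereas Theorem \ref{thm:known} bounds diagonal matrix entries. When the diagonal entries are small, the paving theorem of Marcus, Spielman and Srivastava \cite{MSS} supplies \emph{some} bounded partition of a Hecke basis of $S_k(\Gamma_0(q))$ whose blocks have small norm. The corollary says that, apart from a small proportion of the space, sorting by the first few Hecke eigenvalues is such a partition, and that the same boxes serve for all weights and levels at once.
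\end{remark}

\begin{remark}\label{rmk:unitary}
The proof gives a rigidity statement with arbitrary coefficients. Let $\lambda$ be a regular system that violates \eqref{eq:bias}, and let $(\rho,\mathcal V)$ be any unitary representation of $\PGL_2^+(\Q)$. Then every square-integrable, $\rho$-equivariant Hecke eigenfunction $G\to\mathcal V$ of level one with eigenvalues $\lambda$ has constant norm almost everywhere.
\end{remark}

\begin{remark}
We have not determined the exceptional systems. In particular, we do not know whether they all come from automorphic forms. Since a sequence of newforms may have exceptional limiting eigenvalues, Theorem \ref{thm:main} does not contain Theorem \ref{thm:known}. Our argument gives no rate.
\end{remark}

\subsection{A brief review of earlier approaches}
Lindenstrauss \cite{Li} proved quantum unique ergodicity for Hecke--Maass forms of large eigenvalue, up to an escape of mass that Soundararajan \cite{So2} later excluded. Brooks and Lindenstrauss \cite{BL} extended the method, on compact surfaces, to approximate eigenfunctions of the Laplacian and one Hecke operator. Theirs is the closest earlier result to Theorem \ref{thm:main}. These arguments need the limit measure to be invariant under the geodesic flow. No such invariance is known beforehand in the weight or prime level aspects.

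The approach of \cite{HS,Ne,NPS} combines Holowinsky's sieve bound for shifted sums \cite{Ho} with Soundararajan's weak subconvexity \cite{So1}. It has recently been carried over to Maass forms of level one by Huang, Thorner and Zenz independently; see \cite{Ze}. Statements about almost all eigenforms in the level aspect appear in \cite{HT}. All of these works treat one exact eigenform at a time. For a quasimode there is no triple product formula, and the Hecke relations say nothing about the Fourier coefficients at integers free of small prime factors.

\subsection{What is new in this paper}
We record the distribution of a quasimode among heights $y$ and Fourier frequencies $t$ as a measure in which $t$ ranges over $\Zh$. There are four steps.

\begin{enumerate}
\item On frequencies with infinitely many prime factors, the measure is a mixture of explicit product measures indexed by $\beta\in(0,1]$. This is a weighted relative of the classification of Bost--Connes states \cite{BC,Nes} and of Radon measures for skew products \cite{Sa}. We prove it by exchanging one large prime factor for another, using a weight in the style of Ramar\'e's identity (see \cite{MR}).

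\item By Kakutani's theorem \cite{Ka}, a rational shift of this part is singular to the whole measure. This replaces the sieve of \cite{Ho}, whose saving is governed by the same sum as in (R2).

\item The components with $\beta<1$ are too heavy in the cusp, and the Hecke relations alone allow them. We show that the copies of such a component at different rational cusps are orthogonal, and then eliminate them by Bessel's inequality.

\item Frequencies with finitely many prime factors behave like those of a fixed cusp form. A Rankin--Selberg identity expresses the Eisenstein period of the limit as $L(s)$ times the Mellin transform of a \emph{positive} measure. The Eisenstein series vanishes at $s=1/2$, so either that measure is zero or \eqref{eq:bias} holds.
\end{enumerate}

The last two steps are the main novelties.

\subsection{Plan for the paper}
In \S\ref{sec:background} we pass to the limit and construct the frequency measure. The first three steps occupy \S\ref{sec:main}. The fourth, which completes the proof of Theorem \ref{thm:criterion}, is in \S\ref{sec:RS}. In \S\ref{sec:proof} we study random systems and deduce Theorem \ref{thm:main} and Corollary \ref{cor:boxes}.

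\subsection{Notation and conventions}
Let $\Gamma=\PSL_2(\Z)$, $G_\Q=\PGL_2^+(\Q)$, $K=\mathrm{PSO}(2)$, and
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad N=n(\R),\qquad\Gamma_\infty=n(\Z).
\]
We use the coordinates $g=n(x)a(y)\theta$ with $\theta\in K$, and identify $Z=N\backslash G$ with the set of pairs $(y,\theta)$.

We write $e(x)=e^{2\pi ix}$, and use the same letter for the resulting character of $\Af/\Zh=\Q/\Z$, where $\Af$ is the ring of finite adeles. For $t\in\Af$, the notation $p\mid t$ means $v_p(t)>0$, and $\omega_x(t)$ is the number of primes $p\le x$ with $p\mid t$. A measure is evaluated on a condition by taking the set that the condition defines, as in $m(y\ge Y)$.

In \S\S\ref{sec:background}--\ref{sec:RS} we fix a regular system $\lambda$ and a $\lambda$-quasimode with $\mu_{F_j}\to\nu$. Note that $\nu(X)\le1$. Implied constants may depend on these data.

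\section{Background on limits of quasimodes}\label{sec:background}

\subsection{The limit space}
We first turn the quasimode into an exact eigenvector.

\begin{lemma}\label{lem:limit}
There is a complex vector space $\mathcal L$ with the following structure.
\begin{enumerate}
\item[(a)] It has a Hermitian pairing $[\,\cdot\,,\cdot\,]$ with values in the complex Radon measures on $G$, such that $[\xi,\xi]\ge0$. It is Hausdorff and complete for the seminorms $[\xi,\xi](C)^{1/2}$ with $C\subset G$ compact. Locally bounded Borel functions $\psi$ act on it, and $[\psi\xi,\eta]=\psi[\xi,\eta]$.
\item[(b)] The group $G_\Q$ acts linearly on the right, with
\[
(\psi\xi)|\alpha=\psi(\alpha\,\cdot)\,(\xi|\alpha),\qquad[\xi|\alpha,\eta|\alpha](C)=[\xi,\eta](\alpha C).
\]
\item[(c)] It contains a $\Gamma$-invariant vector $F$ such that $[F,F]$ is the lift of $\nu$ to $G$ and, for every $p$,
\[
T_pF:=p^{-1/2}\Big(F|a(p)+\sum_{b\bmod p}F|a(1/p)n(b)\Big)=\lambda_pF .
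\]
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\mathbf F_j:G\to\ell^2(\mathbb P^1(\Z/q_j\Z))$ by $\mathbf F_j(g,(0:1)\gamma)=F_j(\gamma g)$ for $\gamma\in\Gamma$. Each $\alpha\in G_\Q$ permutes $\mathbb P^1(\Z/q_j\Z)$ once $j$ is large, and we then put
\[
(\mathbf F_j|\alpha)(g,v)=\mathbf F_j(\alpha g,v\alpha^{-1}).
\]
The function $\mathbf F_j$ is $\Gamma$-invariant, and $\|\mathbf F_j(g)\|^2dg$ is the lift of $\mu_{F_j}$. Upper triangular matrices fix $(0:1)$, so the operator in (c) corresponds to the usual $T_p$.

For fixed $\alpha,\alpha'$, the measures $\langle(\mathbf F_j|\alpha)(g),(\mathbf F_j|\alpha')(g)\rangle\,dg$ have bounded variation on each compact set, uniformly in $j$. Pass to a subsequence along which all of them converge, and call the limits $[F|\alpha,F|\alpha']$. Extend this pairing to formal finite sums $\sum_i\psi_i\cdot F|\alpha_i$. It is positive semidefinite, so
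\[
|[\xi,\eta]|(C)^2\le[\xi,\xi](C)\,[\eta,\eta](C).
\]
Take for $\mathcal L$ the Hausdorff completion. The pairing and the two actions extend by continuity. The vectors $F|\gamma-F$ and $T_pF-\lambda_pF$ are null for every seminorm, which gives (c).
\end{proof}

From now on we use only Lemma \ref{lem:limit} and the bound $\nu(X)\le1$. Taking $\mathcal L=L^2_{\mathrm{loc}}(G,\mathcal V)$ with $(\xi|\alpha)(g)=\rho(\alpha)^{-1}\xi(\alpha g)$ will therefore justify Remark \ref{rmk:unitary}.

\subsection{Frequencies}
Call $\xi\in\mathcal L$ \emph{periodic} if $\xi|n(M)=\xi$ for some positive integer $M$. For $\xi,\eta$ with common period $M$ and a relatively compact Borel set $B\subset Z$, put
\[
\langle\xi,\eta\rangle_B=\frac1M[\xi,\eta]\big(0\le x<M,\ (y,\theta)\in B\big),\qquad\|\xi\|_B^2=\langle\xi,\xi\rangle_B .
\]
This does not depend on $M$. By Fourier series,
\begin{equation}\label{eq:Ninv}
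[\xi,\eta]\text{ is left $N$-invariant if }\langle e(hx)\xi,\eta\rangle_B=0\text{ for all }h\in\Q^\times\text{ and all }B .
\end{equation}

The vectors of period $M$ supported over $B$ form a Hilbert space. The group $\Q/M\Z$ acts on it unitarily by $\xi\mapsto\xi|n(r)$, commuting with functions on $Z$, and its dual group is $M^{-1}\Zh$. The spectral theorem, applied for all $B$ and $M$, gives a projection-valued measure $\Pi$ on $\Af$, acting on periodic vectors, with
\[
\xi|n(r)=\int e(rt)\,d\Pi(t)\xi\qquad(r\in\Q).
\]
For an ordinary Fourier series, $\Pi(E)$ would keep the terms $e(nx)$ with $n\in E$.

For rational $d>0$ put $V_d\xi=d^{-1/2}\xi|a(d)$. From the definitions and the relation $a(d)n(r)=n(dr)a(d)$, we obtain for $h\in\Q$
\begin{equation}\label{eq:cov}
\Pi(E+h)e(hx)=e(hx)\Pi(E),\qquad\Pi(dE)V_d=V_d\Pi(E),\qquad\|V_d\xi\|_B=\|\xi\|_{dB}.
\end{equation}
Here $dB$ is obtained from $B$ by multiplying $y$ by $d$.

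For a positive integer $d$ and $\xi$ of period $1$, put
\[
U_d\xi=d^{-1/2}\sum_{b\bmod d}\xi|a(1/d)n(b)=V_{1/d}\,\Pi(d\Zh)\xi .
\]
Then $U_{dd'}=U_dU_{d'}$ and $U_pV_p=1$, and $U_p$ commutes with $V_{p'}$ for $p'\ne p$. Since $T_p=U_p+V_p$, we have
\begin{gather}
U_pF=(\lambda_p-V_p)F,\qquad U_{p^2}F=(\lambda(p^2)-\lambda_pV_p)F,\label{eq:U}\\
\Pi(p\Zh)F=(\lambda_pV_p-V_{p^2})F.\label{eq:div}
\end{gather}

\subsection{The frequency measure}
Let $m$ be the Radon measure on $Z\times\Zh$ defined by
\[
m(B\times E)=\|\Pi(E)F\|_B^2 .
\]
For a function $\psi\ge0$ on $Z$, unfolding gives
\begin{equation}\label{eq:unfold}
m(\psi)=\int_X\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\psi(\gamma g)\,d\nu(g).
\end{equation}
The number of cosets with $\Im\gamma z\ge Y$ is $O(1+1/Y)$, uniformly in $z$ \cite[Lemma 2.10]{Iw}. Hence
\begin{equation}\label{eq:apriori}
m(y\ge Y)\ll1+1/Y\qquad(Y>0).
\end{equation}
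In particular $m(y\ge Y)\to0$ as $Y\to\infty$.

Put $\tau_n(y,\theta,t)=(y/n,\theta,nt)$. Call a Radon measure $m'$ on $Z\times\Zh$ \emph{conformal} if, for every $p$, it gives no mass to $\{v_p=\infty\}$ and
\begin{equation}\label{eq:conformal}
\int_{v_p=j}\psi\,dm'=\lambda(p^j)^2\int_{v_p=0}\psi\circ\tau_{p^j}\,dm'\qquad(j\ge1,\ \psi\ge0).
\end{equation}

\begin{lemma}\label{lem:conformal}
The measure $m$ is conformal.
\end{lemma}

\begin{proof}
Let $F^{(j)}=\Pi(v_p=j)F$, so that $F^{(-1)}=0$. By \eqref{eq:div} and \eqref{eq:cov},
\[
F^{(j)}=\lambda_pV_pF^{(j-1)}-V_p^2F^{(j-2)}\qquad(1\le j\le\infty).
\]
For finite $j$, induction gives $F^{(j)}=\lambda(p^j)V_{p^j}F^{(0)}$. Together with \eqref{eq:cov}, this is \eqref{eq:conformal}.

The vectors $u_j=V_p^jF^{(\infty)}$ satisfy $u_{j+2}=\lambda_pu_{j+1}-u_j$, and $\|u_j\|_B\le\|F\|_{p^jB}\to0$. The characteristic roots of the recurrence have modulus one, so a solution that tends to zero vanishes. Thus $F^{(\infty)}=0$.
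\end{proof}

Let $\mathcal J\subset\Zh$ be the set of $t$ with infinitely many prime divisors. Write $m=m_\infty+m_{\mathrm{fin}}$, where $m_\infty$ is the restriction of $m$ to $Z\times\mathcal J$. Both summands are conformal.

\section{Main estimates}\label{sec:main}
The rest of the paper uses only the following consequence of this section.

\begin{theorem}\label{thm:infinite}
There is $c_0\ge0$ such that $m_\infty(y\ge Y)=c_0/Y$ for all $Y>0$. If $m_{\mathrm{fin}}=0$, then $\nu$ is a multiple of $\mu$.
\end{theorem}

\subsection{Exchanging one prime factor}

\begin{lemma}\label{lem:sparse}
We have $\omega_x(t)=o(x/\log x)$ as $x\to\infty$, $m$-almost everywhere.
\end{lemma}

\begin{proof}
Let $B=[a,b]\times K$, and let $\delta_r(t)$ be the proportion of the primes in $(2^r,2^{r+1}]$ that divide $t$. By \eqref{eq:div},
\[
m(B\times p\Zh)\le8\|F\|_{pB}^2+2\|F\|_{p^2B}^2 .
\]
Averaging over $p$ gives
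\[
\int_{B\times\Zh}\delta_r\,dm\le8\,m(2^ra\le y\le2^{r+1}b)+2\,m(4^ra\le y\le4^{r+1}b).
\]
The right side is summable over $r\ge0$ by \eqref{eq:apriori}. So $\delta_r\to0$ almost everywhere.
\end{proof}

For $s\ge1$ put $\ell_s(y,\theta,t)=(y/s,\theta,t)$.

\begin{proposition}\label{prop:exchange}
Let $m'\le m_\infty$ be conformal. Then $m'$ is invariant under $t\mapsto ut$ for all $u\in\Zh^\times$, and $\ell_{s*}m'\le s\,m'$ for all $s\ge1$.
\end{proposition}

\begin{proof}
Let $\phi\ge0$ be a continuous function on $Z\times\Zh$ that is supported in $a\le y\le b$ and depends on $t$ only modulo $Q$. Put $\phi'(y,\theta,t)=\phi(sy,\theta,ut)$. Both assertions follow once we show
\begin{equation}\label{eq:goal}
m'(\phi')\ge s^{-1}m'(\phi).
\end{equation}

Fix a small $\eps>0$, and let $P$ be large in terms of $\eps,\phi,s$. Set
\[
w(t)=\sum_{p>P,\ p\mid t}p^{-2v_p(t)},
\]
which is positive $m'$-almost everywhere. For $\psi\ge0$ define
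\[
\psi^\sharp(y,\theta,t)=\sum_{\substack{n=p^j,\ j\ge1\\p>P,\ p\nmid t}}\frac{\lambda(n)^2}{1+n^2w(t)}\,\psi(y/n,\theta,nt).
\]
Insert the identity $1=\sum_{p>P,\,p\mid t}p^{-2v_p(t)}/w(t)$ into $m'(\psi)$ and apply \eqref{eq:conformal}. Since $w(nt)=n^{-2}+w(t)$ for the $n$ in the sum, we find
\begin{equation}\label{eq:sharp}
m'(\psi)=m'(\psi^\sharp).
\end{equation}

Let $W$ be the set of $t$ with $\omega_x(t)\le\eps x/\log x$ for all $x\ge P$. Let $W'$ be the set of $(y,\theta,t)$ with $t\in W$ and $y\ge aP$. If $nt\in W$ then $t\in W$, and $\phi^\sharp$ vanishes for $y<aP$. So \eqref{eq:sharp} gives
\begin{equation}\label{eq:W}
m'(1_W\phi)\le m'(1_{W'}\phi^\sharp).
\end{equation}

Fix a nonzero continuous $\phi_0\ge0$ that depends only on $y$ and is supported in $[a/2,a]$. Write $\psi^\circ$ for the average of $\psi$ over $\Zh^\times$. We claim that on $W'$, for $\psi\in\{\phi,\phi',\phi_0\}$,
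\begin{equation}\label{eq:asymp}
\psi^\sharp=\frac1{\log y}\int_P^\infty\frac{\psi^\circ(y/x,\theta,t)}{1+x^2w(t)}\,dx+O(\eps R),\qquad R=\frac{y}{(1+y^2w(t))\log y},
\end{equation}
with an implied constant independent of $\eps$ and $P$.

Only $n\asymp y$ contribute to $\psi^\sharp$. The proper prime powers contribute $O(y^{-1/3}R)$, because $|\lambda(p^j)|\le j+1$. Restoring the primes that divide $t$ costs $O(\eps R)$, because $t\in W$. We evaluate the resulting sum over primes by (R1) in each reduced class modulo $Q$. This evaluation is uniform: the functions
\[
v\longmapsto\psi(1/v,\theta,t)\,\frac{1+y^2w}{1+v^2y^2w}\qquad(w\ge0)
\]
have a common compact support and are uniformly bounded and equicontinuous, and the condition $p>P$ only restricts $v=p/y$ to a half-line. This proves \eqref{eq:asymp}.

For $\psi=\phi_0$ the condition $x\ge P$ is automatic on $W'$, so $\phi_0^\sharp\gg R$ there. For $\psi=\phi'$ the integral in \eqref{eq:asymp} equals
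\[
s\int_{P/s}^\infty\frac{\phi^\circ(y/x,\theta,t)}{1+s^2x^2w(t)}\,dx\ge s^{-1}\int_P^\infty\frac{\phi^\circ(y/x,\theta,t)}{1+x^2w(t)}\,dx .
\]
Thus $(\phi')^\sharp\ge s^{-1}\phi^\sharp-O(\eps)\phi_0^\sharp$ on $W'$. Integrating and using \eqref{eq:sharp} and \eqref{eq:W}, we obtain
\[
m'(\phi')\ge s^{-1}m'(1_W\phi)-O(\eps)\,m'(\phi_0).
\]
As $P\to\infty$, the set $W$ increases to a set of full measure by Lemma \ref{lem:sparse}. Letting $\eps\to0$ afterwards proves \eqref{eq:goal}.
\end{proof}

\subsection{Reduction to product measures}
For $\beta>0$, let $\pi_\beta$ be the $\Zh^\times$-invariant probability measure on $\Zh$ under which the valuations $v_p$ are independent and
\[
\pi_\beta(v_p=j)=\lambda(p^j)^2p^{-j\beta}/L_p(\beta).
\]
It is a product of measures on the rings $\Z_p$.

\begin{proposition}\label{prop:product}
There is a Borel function $\beta$ on $Z\times\Zh$, with values in $(0,1]$, such that for all $Y>0$, $s\ge1$ and all Borel sets $J\subset(0,1]$ and $E\subset\Zh$,
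\begin{equation}\label{eq:product}
m_\infty(y\ge sY,\ \beta\in J,\ t\in E)=\int_{y\ge Y,\ \beta\in J}s^{-\beta}\pi_\beta(E)\,dm_\infty .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathfrak I$ be the $\sigma$-algebra of Borel sets $A$ such that $1_A\circ\tau_{p^j}=1_A$ holds $m_\infty$-almost everywhere on $\{v_p=0\}$ whenever $\lambda(p^j)\ne0$. For bounded $\varrho\ge0$, the measure $\varrho\,m_\infty$ is conformal exactly when $\varrho$ is $\mathfrak I$-measurable.

The map $\ell_s$ commutes with every $\tau_n$, so $\ell_{s*}m_\infty$ is conformal. By Proposition \ref{prop:exchange} it equals $\varrho_sm_\infty$ for an $\mathfrak I$-measurable function $0\le\varrho_s\le s$. Applying that proposition to the restrictions of $m_\infty$ to $A\in\mathfrak I$ and to its complement shows that
\[
\ell_{s*}(1_Am_\infty)=\varrho_s1_Am_\infty .
\]
It follows that $\varrho_{ss'}=\varrho_s\varrho_{s'}$ almost everywhere, and that
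\begin{equation}\label{eq:scale}
m_\infty(A,\ y\ge sY,\ t\in E)=\int_{A,\ y\ge Y,\ t\in E}\varrho_s\,dm_\infty .
\end{equation}

The left side of \eqref{eq:scale} is nonincreasing in $s$. Taking $A=\{\varrho_{s'}>\varrho_s\}$, we see that $\varrho_{s'}\le\varrho_s\le1$ almost everywhere for $s'>s$. Define $\beta\in[0,\infty]$ by $\varrho_2=2^{-\beta}$. Multiplicativity gives $\varrho_s=s^{-\beta}$ when $s>1$ is a rational power of $2$, and monotonicity extends this to each $s>1$.

Letting $s\to\infty$ in \eqref{eq:scale} shows that $\{\beta=0\}$ is null. For $\eps>0$, \eqref{eq:scale} and \eqref{eq:apriori} give
\[
m_\infty(\beta\ge1+\eps,\ y\ge Y)\le s^{-1-\eps}m(y\ge Y/s)\longrightarrow0\qquad(s\to\infty).
\]
So we may take $\beta$ to have values in $(0,1]$.

Let $\mathcal P$ be a finite set of primes, let $d=\prod_{p\in\mathcal P}p^{j_p}$, and let $A=\{\beta\in J\}$. By conformality and \eqref{eq:scale},
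\[
m_\infty(A,\ y\ge Y,\ v_p=j_p\text{ on }\mathcal P)=\int_{A,\ y\ge Y,\ v_p=0\text{ on }\mathcal P}\lambda(d)^2d^{-\beta}\,dm_\infty .
\]
So on $\{y\ge Y\}$ the conditional law of the valuations, given $\beta$, is their law under $\pi_\beta$. Each measure $1_Am_\infty$ is $\Zh^\times$-invariant by Proposition \ref{prop:exchange}, so the conditional law of $t$ is $\pi_\beta$. With \eqref{eq:scale}, this gives \eqref{eq:product}.
\end{proof}

We record three properties of $\pi_\beta$. First,
\begin{equation}\label{eq:prob}
\lambda_p^2p^{-\beta}\ll_\beta\pi_\beta(p\mid t)\ll_\beta p^{-\beta},\qquad\pi_1(p\mid t)=\lambda_p^2/p+O(p^{-2}).
\end{equation}
Next put
\[
\mathcal A=\{t\in\Af:\ \omega_x(t)/\log x\to\infty\}.
\]
By (R1) and the strong law for independent indicator variables, $\pi_\beta(\mathcal A)=1$ for $\beta<1$. Finally, for the same reasons, $\omega_x(t)/\log x\to0$ holds $\pi_1$-almost surely. Consequently, up to $m$-null sets, $\{t\in\mathcal A\}$ is the part of $Z\times\mathcal J$ on which $\beta<1$, and
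\begin{equation}\label{eq:few}
\omega_x(t)/\log x\to0\qquad m\text{-almost everywhere outside }\{t\in\mathcal A\}.
\end{equation}

\subsection{Vanishing of shifted correlations}

\begin{lemma}\label{lem:kakutani}
There is a $\Q^\times$-invariant Borel set $\mathcal U\subset\Af$ such that $m(t\in\mathcal U)=0$ and, for each $h\in\Q^\times$, we have $t+h\in\mathcal U$ almost everywhere for $m_\infty$.
\end{lemma}

\begin{proof}
Consider the random set of primes that contains each $p$ independently with probability $1/p$. By \eqref{eq:prob} and (R2),
\[
\sum_p\big(\pi_1(p\mid t)^{1/2}-p^{-1/2}\big)^2=\infty .
\]
By Kakutani's theorem \cite{Ka}, the law of the random set is singular to the law of $\{p:p\mid t\}$ under $\pi_1$. Choose a Borel family $\mathcal F$ of sets of primes that has full measure for the first law and is null for the second.

We may remove from $\mathcal F$ the finite sets and the sets whose counting function is not $o(\log x)$. We may then keep only those sets all of whose finite modifications lie in $\mathcal F$. The family still has full measure for the first law. Let
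\[
\mathcal U=\{t\in\Af:\ \{p:p\mid t\}\in\mathcal F\}.
\]
This set is $\Q^\times$-invariant. It is null for $m_{\mathrm{fin}}$, for $\pi_1$, and, being disjoint from $\mathcal A$, for every $\pi_\beta$ with $\beta<1$. Hence it is null for $m$.

Fix $h\in\Q^\times$ and $\beta\in(0,1]$. Under $\pi_\beta$ the events $p\mid t+h$ are independent. When $h$ is a unit at $p$, the event has probability
\[
\frac{1-\pi_\beta(p\mid t)}{p-1}=\frac1p+O_\beta(p^{-1-\beta}).
\]
The errors are summable. So $\{p:p\mid t+h\}$ can be coupled with the random set in such a way that the two almost surely differ at only finitely many primes. Thus $\pi_\beta(t+h\in\mathcal U)=1$, and Proposition \ref{prop:product} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:invariance}
Let $E\subset\mathcal J$ be Borel, and let $\xi=\Pi(E)F$. Then $[\xi,\eta]$ is left $N$-invariant for $\eta=\xi$, and for $\eta=V_dF$ with any rational $d>0$.
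\end{corollary}

\begin{proof}
By Lemma \ref{lem:kakutani} and \eqref{eq:cov}, the projection $\Pi(\mathcal U)$ kills $\eta$ and fixes $e(hx)\xi$ for every $h\in\Q^\times$. Apply \eqref{eq:Ninv}.
\end{proof}

\subsection{Orthogonality between cusps}

\begin{proposition}\label{prop:cusps}
The vector $\xi=\Pi(\mathcal A)F$ is zero.
\end{proposition}

\begin{proof}
Let $\gamma\in\Gamma$ have lower left entry $c\ne0$. We first show that
\begin{equation}\label{eq:orth}
[\xi,\xi|\gamma]=0 .
\end{equation}

For large $P$ put $\eps=1/\log P$ and
\[
F_P=\prod_{|c|<p\le P}\big(1-\eps\,\Pi(p\Zh)\big)F .
\]
The operator here multiplies the frequency $t$ by $(1-\eps)^{\omega_P(t)-\omega_{|c|}(t)}$. As $P\to\infty$, this tends to $0$ on $\mathcal A$, and by \eqref{eq:few} it tends to $1$ almost everywhere else. Dominated convergence gives
\begin{equation}\label{eq:FP}
F_P\longrightarrow F-\xi\qquad\text{in }\mathcal L .
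\end{equation}
On the other hand, \eqref{eq:div} gives a finite expansion
\[
F_P=\prod_{|c|<p\le P}(1-\eps\lambda_pV_p+\eps V_{p^2})F=\sum_dr_dV_dF .
\]
Here $d$ runs over the cubefree products of primes in $(|c|,P]$, and we have $r_1=1$ and $|r_d|\le(2\eps)^{\omega(d)}$, where $\omega(d)$ counts distinct prime factors.

Since $(c,d)=1$, the first column of the integral matrix $a(d)\gamma$ is primitive. Therefore
\[
a(d)\gamma\in\Gamma\begin{pmatrix}1&b_0\\0&d\end{pmatrix}=\Gamma\,a(1/d)n(b_0)
\]
for some integer $b_0$, and so $(V_dF)|\gamma=d^{-1/2}F|a(1/d)n(b_0)$.

As $\xi$ has period $1$, the measure $[\xi,F|a(1/d)n(b)]$ with $b\in\Z$ is the translate by $n(b)$ of $[\xi,F|a(1/d)]$. By Corollary \ref{cor:invariance} it does not depend on $b$. Averaging over $b$ modulo $d$ yields the exact formula
\begin{equation}\label{eq:key}
[\xi,(V_dF)|\gamma]=d^{-1}[\xi,U_dF].
\end{equation}

By \eqref{eq:cov} and \eqref{eq:apriori}, $\|V_nF\|_B\ll_B1$ uniformly in the positive integer $n$. Hence \eqref{eq:U} gives $\|U_dF\|_B\ll_B5^{\omega(d)}$. For compact $C\subset G$, we deduce that
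\[
\big|[\xi,F_P|\gamma]-[\xi,F]\big|(C)\ll_C\sum_{d>1}\frac{(10\eps)^{\omega(d)}}d\le\prod_{p\le P}\Big(1+\frac{20}{p\log P}\Big)-1,
\]
which tends to $0$. By \eqref{eq:FP} and the invariance $F|\gamma=F$, the measures $[\xi,F_P|\gamma]$ also tend to $[\xi,F]-[\xi,\xi|\gamma]$. This proves \eqref{eq:orth}.

The measure $[\xi,F-\xi]$ is left $N$-invariant by Corollary \ref{cor:invariance}, and $\langle\xi,F-\xi\rangle_B=0$ for every $B$. Thus $[\xi,F]=[\xi,\xi]$. Translating this identity and \eqref{eq:orth} by $\Gamma$, we see that the vectors $\xi|\gamma$ with $\gamma\in\Gamma_\infty\backslash\Gamma$ are pairwise orthogonal and satisfy $[\xi|\gamma,F]=[\xi|\gamma,\xi|\gamma]$. Positivity of the pairing on $F-\sum\xi|\gamma$, for finite sums, now gives
\[
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}[\xi|\gamma,\xi|\gamma]\le[F,F].
\]
Integrating over $\Gamma\backslash G$ and unfolding, we obtain $m(t\in\mathcal A)\le\nu(X)\le1$.

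Finally, take $s=2$, $J=(0,1)$ and $E=\Zh$ in \eqref{eq:product}, and let $Y\to0$. This gives
\[
m(t\in\mathcal A)=\int_{t\in\mathcal A}2^{-\beta}\,dm .
\]
The left side is finite and $\beta>0$, so both sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
By Proposition \ref{prop:cusps}, $\beta=1$ holds $m_\infty$-almost everywhere. The first assertion then follows from \eqref{eq:product}.

If $m_{\mathrm{fin}}=0$, then $F=\Pi(\mathcal J)F$, and Corollary \ref{cor:invariance} shows that $[F,F]$ is left $N$-invariant. It is also left $\Gamma$-invariant. These two groups generate $G$, so $[F,F]$ is a multiple of Haar measure.
\end{proof}

\section{A Rankin--Selberg identity for the limit}\label{sec:RS}
Let $m_0$ be the restriction of $m$ to $Z\times\Zh^\times$. By conformality,
\begin{equation}\label{eq:fin}
m_{\mathrm{fin}}=\sum_{n\ge1}\lambda(n)^2\,\tau_{n*}m_0 .
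\end{equation}
Property (R3) implies $\sum_{n\le x}\lambda(n)^2\asymp x$ for $x\ge1$. Therefore
\[
m_{\mathrm{fin}}(y\ge Y)\asymp Y^{-1}\int_{y\ge Y}y\,dm_0 .
\]
Letting $Y\to0$ and using \eqref{eq:apriori} gives the first bound below. With Theorem \ref{thm:infinite}, it implies the second:
\begin{equation}\label{eq:tail}
\int y\,dm_0<\infty,\qquad m(y\ge Y)\ll1/Y\quad(Y>0).
\end{equation}

Let $E(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}(\Im\gamma z)^s$, viewed as a function on $X$. We need the following facts, which can be read from its Fourier expansion \cite[\S3.4]{Iw}. It is holomorphic near $[\frac12,\infty)$, apart from a simple pole at $s=1$. It vanishes identically at $s=\frac12$. On the standard fundamental domain,
\[
E(z,s)=y^s+O(y^{1-\Re s}),
\]
locally uniformly in $s$ away from the poles.

By \eqref{eq:unfold} and \eqref{eq:tail}, the $\nu$-measure of the part of that domain above height $Y$ is $O(1/Y)$. Hence
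\[
D(s)=\int_XE(z,s)\,d\nu
\]
is holomorphic near $[\frac12,1)$, and $D(\frac12)=0$.

\begin{proposition}\label{prop:RS}
For $\frac12<\sigma<1$, the integral $\int y^\sigma\,dm_0$ is finite and
\[
D(\sigma)=L(\sigma)\int y^\sigma\,dm_0 .
\]
\end{proposition}

\begin{proof}
The unfolded integral $\int y^s\,dm$ need not converge for any $s$, so we truncate it, as in \cite{Za}. For $\Re s>1$ put
\[
I(s)=\int_{y\le1}y^s\,dm .
\]
We evaluate this in two ways.

For $z$ in the standard fundamental domain, only the trivial coset can have $\Im\gamma z>1$. By \eqref{eq:unfold},
\[
I(s)=\int\big(E(z,s)-1_{y>1}\,y^s\big)\,d\nu,
\]
the integral being over that domain. So $I(s)$ continues to a neighborhood of $[\frac12,\infty)$, with at most a simple pole at $1$, and
\begin{equation}\label{eq:I1}
I(\sigma)=D(\sigma)-\int_{y>1}y^\sigma\,dm\qquad(\tfrac12<\sigma<1).
\end{equation}

On the other hand, Theorem \ref{thm:infinite} and \eqref{eq:fin} give, for $\Re s>1$,
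\begin{equation}\label{eq:I2}
I(s)=\frac{c_0}{s-1}+L(s)A(s)+H(s),
\end{equation}
where
\[
A(s)=\int_{y\le1}y^s\,dm_0,\qquad H(s)=\int_{y>1}y^s\Big(L(s)-\sum_{n<y}\frac{\lambda(n)^2}{n^s}\Big)\,dm_0 .
\]
By (R3) and partial summation, the integrand of $H$ is $\kappa y/(s-1)+O(y)$, locally uniformly for $\Re s>1-\delta$. Near any point of $(\frac12,1)$, both $y^sL(s)$ and $y^s\sum_{n<y}\lambda(n)^2n^{-s}$ are $O(y)$. In view of \eqref{eq:tail}, $H$ therefore continues along $(\frac12,\infty)$ with at most a simple pole at $1$.

The function $L$ has a simple pole at $1$ and, by (R4), no zero on $(\frac12,\infty)$. Solving \eqref{eq:I2} for $A$ shows that $A$ continues holomorphically along $(\frac12,\infty)$. But $A$ is the Laplace transform of a positive measure, so by Landau's theorem \cite[Ch.~II, \S5]{Wi} a finite abscissa of convergence is a singularity. Hence the integral defining $A(\sigma)$ converges for all $\sigma>\frac12$.

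For $\frac12<\sigma<1$ we have
\[
\frac{c_0}{\sigma-1}=-\int_{y>1}y^\sigma\,dm_\infty,\qquad H(\sigma)=L(\sigma)\int_{y>1}y^\sigma\,dm_0-\int_{y>1}y^\sigma\,dm_{\mathrm{fin}} .
\]
Substituting these into \eqref{eq:I2} and comparing with \eqref{eq:I1} proves the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that $\nu$ is not a multiple of $\mu$. By Theorem \ref{thm:infinite} and \eqref{eq:fin}, the positive measure $m_0$ is nonzero. So $\int y^\sigma\,dm_0$ is bounded away from zero for $\frac12<\sigma<1$. Proposition \ref{prop:RS} then gives
\[
|L(\sigma)|\ll|D(\sigma)|\ll\sigma-\tfrac12\qquad\text{as }\sigma\downarrow\tfrac12 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
It remains to check that Theorem \ref{thm:criterion} applies to a random system.

\begin{lemma}\label{lem:random}
With respect to $\mathbb P$, almost every system is regular and violates \eqref{eq:bias}.
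\end{lemma}

\begin{proof}
The Plancherel measure at $p$ has density $1+O(1/p)$ with respect to the Sato--Tate measure. Thus
\[
\mathbb E\lambda_p^2=1+O(1/p),\qquad\mathbb E\lambda_p^4=2+O(1/p),\qquad\mathbb E(|\lambda_p|-1)^2\gg1 .
\]
The strong law of large numbers and the prime number theorem in progressions give (R1) and (R2) almost surely.

Put $L^*(s)=L(s)/\zeta(s)=\prod_pL_p^*(s)$. If $\lambda_p=\alpha+\bar\alpha$ with $|\alpha|=1$, then
\[
L_p^*(s)=\frac{1+p^{-s}}{(1-\alpha^2p^{-s})(1-\bar\alpha^2p^{-s})}.
\]
For $\sigma=\Re s\ge\frac12$, this gives
\[
\log L_p^*(s)=\frac{\lambda_p^2-1}{p^s}+\frac{b_p}{p^{2s}}+O(p^{-3\sigma}),\qquad b_p=\tfrac12(\lambda_p^4-4\lambda_p^2+1),
\]
where $\mathbb Eb_p=-\frac12+O(1/p)$. By Kolmogorov's convergence theorem, almost surely the series
\[
\Xi(s)=\sum_p(\lambda_p^2-\mathbb E\lambda_p^2)p^{-s}\qquad\text{and}\qquad\sum_p(b_p-\mathbb Eb_p)p^{-2s}
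\]
converge for $\sigma>\frac12$ and $\sigma>\frac14$ respectively. Then $L^*$ is holomorphic and nonzero for $\sigma>\frac12$. Since $\zeta$ has no zero on $[\frac12,1)$, we obtain (R4), and as $\sigma\downarrow\frac12$,
\[
\log|L(\sigma)|=\Xi(\sigma)-\tfrac12\sum_pp^{-2\sigma}+O(1)=\Xi(\sigma)+\tfrac12\log(\sigma-\tfrac12)+O(1).
\]
We have $\mathbb E\,\Xi(\sigma)^2\ll|\log(\sigma-\frac12)|$. So $\Xi(\sigma)/\log(\sigma-\frac12)$ tends to zero in mean square, and hence almost surely along some sequence $\sigma\downarrow\frac12$. Along that sequence $|L(\sigma)|=(\sigma-\frac12)^{1/2+o(1)}$, so \eqref{eq:bias} fails.

For (R3), note that $\mathbb E|L_p^*(s)|^2=1+O(p^{-4/3})$ when $\sigma\ge\frac23$. Independence and Fatou's lemma give $\mathbb E|L^*(s)|^2\ll1$ in that half-plane. So almost surely
\[
\int_{2/3}^3\int_\R\frac{|L^*(\sigma+it)|^2}{1+t^2}\,dt\,d\sigma<\infty .
\]
The mean value inequality then gives $L^*(\sigma+it)\ll1+|t|$ for $\frac34\le\sigma\le2$.

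Approximate the indicator function of $[0,1]$ from above and below by smooth functions that agree with it outside $[1-\eps,1+\eps]$. Mellin inversion and a shift of contour to $\sigma=\frac45$, together with the nonnegativity of the coefficients, give
\[
\sum_{n\le x}\lambda(n)^2=L^*(1)x+O(\eps x+\eps^{-C}x^{4/5})
\]
for an absolute constant $C$. Taking $\eps$ to be a small negative power of $x$ proves (R3), with $\kappa=L^*(1)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:random} and Theorem \ref{thm:criterion}, for almost every $\lambda$ each limit is of the form $c\mu$. A limit of probability measures has mass at most $1$, so $0\le c\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:boxes}]
For an integer $P\ge2$, let $\Delta_P(\lambda)$ be the supremum of $|\mu_F(\phi)|$ over all $q$ without prime factors $\le P$ and all unit vectors $F\in L^2(X_0(q))$ such that
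\[
\|T_pF-\lambda_pF\|<1/P\qquad(p\le P).
\]
An empty supremum is taken to be $0$. The function $\Delta_P$ is lower semicontinuous, depends only on $(\lambda_p)_{p\le P}$, and is nonincreasing in $P$.

If $\lim_P\Delta_P(\lambda)>0$, then vectors nearly attaining the suprema form a $\lambda$-quasimode having a limit $\nu$ with $\nu(\phi)\ne0$. As $\mu(\phi)=0$, Theorem \ref{thm:main} shows that $\Delta_P\to0$ almost everywhere. Choose $P$ such that $\mathbb P(\Delta_P>\eps)<\eps$.

Partition $\prod_{p\le P}[-2,2]$ into finitely many boxes with sides shorter than $1/P$, and keep those that contain a point $\lambda$ with $\Delta_P(\lambda)\le\eps$. Their total measure exceeds $1-\eps$. If $I$ is one of them and $\lambda\in I$ is such a point, then every unit vector $F\in L^2(q;I)$ occurs in the supremum defining $\Delta_P(\lambda)$. Hence $|\mu_F(\phi)|\le\eps$. The assertion about dimensions is Serre's equidistribution theorem for finitely many primes \cite{Se}.
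\end{proof}

\end{document}
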